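\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\I}{\mathbf{1}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Os}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\supp}{supp}

\title{\textsc{Gaussian chaos over arbitrary measures:\\ non-degeneracy, critical convergence and uniqueness}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
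\maketitle

\begin{abstract}
We give a necessary and sufficient condition on a measure $\sigma$ for the chaos $e^{\gamma h}\sigma$ of a log-correlated Gaussian field $h$ to be non-degenerate. We then construct a critical chaos over every $\sigma$ whose local dimension is at least $\gamma^2/2$, subject to a Dini condition on the error term. This includes harmonic measure for every bounded simply connected planar domain. The limit does not depend on the mollifier. Any other deterministic normalisation that converges on all Borel sets gives the same limit, up to a deterministic density. Below dimension $\gamma^2/2$ no such measure exists.
\end{abstract}

\section{Introduction}

Gaussian multiplicative chaos gives a meaning to the random measure
\[ e^{\gamma h(x)-\frac{\gamma^2}{2}\E[h(x)^2]}\,\sigma(dx), \]
where $h$ is a log-correlated Gaussian field, $\gamma>0$, and $\sigma$ is a deterministic reference measure. Kahane \cite{Kah} allowed a general $\sigma$ from the start. This generality is needed in applications: Liouville Brownian motion and quantum lengths of curves, for instance, involve chaos over singular measures. One regularises $h$ and asks whether the resulting measures have a non-zero limit. They do if $\sigma$ has dimension larger than $\gamma^2/2$, and they do not if it has smaller dimension \cite{Kah,Ber}. As far as we know, no necessary and sufficient condition has been available.

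For Lebesgue measure on $\R^d$ the borderline is $\gamma=\sqrt{2d}$. The limit is then zero, but the derivative and Seneta--Heyde normalisations recover a non-trivial \emph{critical} chaos \cite{DRSV1,DRSV2}. The works \cite{JS,HRV,Pow,JSW,Lac1} showed that this measure is canonical: it arises from all reasonable convolution approximations, for a large class of fields.

Much less is known at criticality for other $\sigma$. The existing results \cite{RV,Lac2} keep the normalisations of the Lebesgue case. They need $\log\sigma(B(x,r))$ to stay within $o(\sqrt{\log(1/r)})$ of a multiple of $\log r$. Many natural singular measures, such as self-similar measures with unequal weights, have Gaussian fluctuations of exactly the order $\sqrt{\log(1/r)}$, and so are excluded.

In this article we treat both questions for general $\sigma$. Let $h$ be a centred Gaussian field on a domain $D\subset\R^d$ with
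\begin{equation}\label{eq:cov}
\cov(h(x),h(y))=-\log|x-y|+g(x,y),\qquad g\in H^s_{\rm loc}(D\times D)\text{ for some }s>d.
\end{equation}
The planar Gaussian free field is an example. A \emph{mollifier} is a probability measure $\theta$ on the closed unit ball with $\sup_y\int|x-y|^{-\alpha}\theta(dx)<\infty$ for some $\alpha>0$. Let $\theta_\eps$ be its image under $x\mapsto\eps x$, and let $h_\eps$ be the continuous version of $h\star\theta_\eps$. Throughout, $\sigma$ is a finite measure with compact support in $D$, and
\[ \mu_\eps(dx):=e^{\gamma h_\eps(x)-\frac{\gamma^2}{2}\var h_\eps(x)}\,\sigma(dx). \]
Let $\mathsf B$ be a standard linear Brownian motion. We call a point $x$ \emph{regular} if
\begin{equation}\label{eq:regular}
\sup_{t\ge0}\ e^{\gamma \mathsf B_t+\frac{\gamma^2}{2}t}\,\sigma(B(x,e^{-t}))<\infty\quad\text{almost surely},
\end{equation}
and we write $\mathcal R$ for the set of regular points.

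\begin{theorem}\label{thm:criterion}
For every $\gamma$ and $\sigma$, the following hold as $\eps\to0$. For each Borel set $\Os\subset\mathcal R$, $\mu_\eps(\Os)$ converges in $L^1$. On the other hand, $\mu_\eps(D\setminus\mathcal R)\to0$ in probability. In particular, the chaos is non-degenerate if and only if $\sigma(\mathcal R)>0$.
\end{theorem}

Suppose for example that $\log\sigma(B(x,e^{-t}))=-\gamma^2t/2-\gamma\sqrt t\,\psi(t)+O(\log t)$, with $\psi$ positive and non-decreasing. By Kolmogorov's test, $x$ is then regular if and only if $\int^\infty\psi(t)e^{-\psi(t)^2/2}\,dt/t<\infty$.

We turn to the critical theory. Our only assumption is that, for $\sigma$-almost every $x$,
\begin{equation}\label{eq:dini}
\sigma(B(x,r))\le r^{\gamma^2/2}e^{\rho_0(\log(1/r))}\quad\text{for all $r$ small enough (depending on $x$)},
\end{equation}
where $\rho_0\ge0$ is concave and non-decreasing with $\int_1^\infty\rho_0(t)t^{-2}dt<\infty$. One may take $\rho_0(t)$ of order $t/\log^2t$.

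The normalisation depends on $x$ and is computed from $\sigma$ as follows. Let $Q_n(x)$ be the half-open dyadic cube of side $2^{-n}$ containing $x$, and put
\[ f_n(x):=-\log\big(2^{n\gamma^2/2}\sigma(Q_n(x))\big),\qquad \rho(n):=2\rho_0(n)+\sqrt n. \]
Under $\bP$, let $S$ be a random walk from $0$ with centred Gaussian steps of variance $v:=\gamma^2\log2$. Starting from $p_0=1$, define recursively
\begin{equation}\label{eq:recursion}
\begin{split}
b_n(x)&:=\max\big\{f_n(x)+2\log(n+1)+\log p_{n-1}(x),\ -\rho(n)\big\},\\
p_n(x)&:=\bP\big(S_j\le b_j(x)\text{ for }1\le j\le n\big).
\end{split}
\end{equation}
Finally, let $n(\eps)$ be the largest integer $n$ with $n2^n\le1/\eps$, and set
\[ M_\eps(dx):=\frac{\mu_\eps(dx)}{p_{n(\eps)}(x)}. \]

We say that random measures $\nu_i$ converge \emph{setwise} to a finite random measure $\nu$ if $\nu_i(\Os)\to\nu(\Os)$ in probability for every Borel set $\Os$. This implies weak convergence in probability. A \emph{renormalisation} is any sequence $c_i\mu_{\eps_i}$, where $\eps_i\to0$ and each $c_i$ is a deterministic, bounded, non-negative Borel function.

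\begin{theorem}\label{thm:critical}
Suppose that $\sigma$ satisfies \eqref{eq:dini}.
\begin{enumerate}[(i)]
\item As $\eps\to0$, $M_\eps$ converges setwise to a finite random measure $M$ that does not depend on $\theta$. Almost surely $M$ has no atoms. For each Borel set $\Os$, we have $M(\Os)>0$ a.s.\ if $\sigma(\Os)>0$, and $M(\Os)=0$ a.s.\ otherwise.
\item If a renormalisation converges setwise, then its limit is $uM$ for some deterministic Borel function $u\ge0$.
\end{enumerate}
\end{theorem}

By (ii), the choices made in \eqref{eq:recursion} affect $M$ only through a deterministic density. The next result shows that the exponent $\gamma^2/2$ in \eqref{eq:dini} cannot be lowered.

\begin{theorem}\label{thm:nogo}
Suppose that $\liminf_{r\to0}\log\sigma(B(x,r))/\log r<\gamma^2/2$ for $\sigma$-almost every $x$. If a renormalisation converges setwise to an almost surely non-atomic measure, then this measure is zero.
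\end{theorem}

Under stronger hypotheses the recursion can be dispensed with.

\begin{corollary}\label{cor:explicit}
Suppose that \eqref{eq:dini} holds with $\rho_0(t)=t^a$. Theorem \ref{thm:critical} remains true after either of the following changes.
\begin{enumerate}[(i)]
\item If $a<1/2$, and $\supp\sigma$ is covered by $r^{-\gamma^2/2}e^{(\log(1/r))^a}$ balls of radius $r$ for all small $r$, replace $M_\eps$ by $\sqrt{\log(1/\eps)}\,\mu_\eps$.
\item If $\max(a,1/2)<a'<2/3$, replace $b_n(x)$ by $\max\{f_n(x)+2\log(n+1),-n^{a'}\}$.
\end{enumerate}
\end{corollary}

Part (i) covers Lebesgue measure and all Ahlfors regular measures of dimension $\gamma^2/2$. Here are two examples beyond the reach of the usual normalisations.

First, let $\sigma$ be harmonic measure for an arbitrary simply connected domain compactly contained in $D\subset\R^2$. By Makarov's theorem \cite{Mak}, $\sigma$ has dimension one, and \eqref{eq:dini} holds for $\gamma=\sqrt2$ with $\rho_0(t)=t^a$, for any $a\in(1/2,1)$. So harmonic measure always carries a canonical chaos at its critical parameter $\sqrt2$.

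Second, let $\sigma$ be the law of a point of $[0,1]$ with i.i.d.\ biased binary digits, and let $\gamma^2/2$ be its dimension. Under $\sigma$, the sequence $f_n$ is itself a centred random walk. By Lemma \ref{lem:walk}(2) below, the normalisation in (ii) is comparable to $\bP(S_j\le f_j(x)+1,\ j\le n)$. Mallein and Mi{\l}o\'s \cite{MM} proved that this equals $n^{-\kappa+o(1)}$ for $\sigma$-almost every $x$, with $\kappa>1/2$. Thus the Seneta--Heyde exponent $1/2$ is not universal.

\bigbreak
\noindent\textbf{Outline.} Section \ref{sec:prelim} reduces the problem to a $\star$-scale invariant field, reviews earlier work, and studies random walks below irregular barriers. Lemma \ref{lem:key} is the main tool: it bounds the effect of moving a barrier, using nothing about the barrier except a lower bound. In Section \ref{sec:barrier} we prove convergence for any barrier that is high enough not to be crossed by the field, and low enough for a second moment bound. The first requirement is roughly $b_n\ge f_n+\log p_n$ and the second is roughly the reverse inequality, which explains \eqref{eq:recursion}. Lemma \ref{lem:key} closes the logarithmic gap between the two. The theorems are deduced in Section \ref{sec:proofs}.

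\section{Preliminaries}\label{sec:prelim}

\subsection{Log-correlated fields and $\star$-scale invariant kernels}

Fix a smooth, radial, positive-definite function $k$ that vanishes outside $B(0,1)$ and has $k(0)=1$. Let $(\Delta Y_j)_{j\ge1}$ be independent, smooth, stationary, centred Gaussian fields on $\R^d$, with covariances
\[ \Gamma_j(x):=\gamma^2\int_{2^{j-1}}^{2^j}\frac{k(ux)}{u}\,du. \]
Put $Y_n=\sum_{j\le n}\Delta Y_j$, $Y=\lim_nY_n$ and $\F_n=\sigma(Y_j:j\le n)$. The field $X=Y/\gamma$ is $\star$-scale invariant, and satisfies \eqref{eq:cov} with a smooth $g$. We have $|\Gamma_j|\le\Gamma_j(0)=v$, and $\Gamma_j(x)=0$ for $|x|\ge2^{1-j}$. Also
\begin{equation}\label{eq:incr}
|\Gamma_j(x)-v|\le C4^j|x|^2,\qquad \E[(Y_n(x)-Y_n(y))^2]\le C4^n|x-y|^2.
\end{equation}
We write
\[ S_n(x):=Y_n(x)-vn,\qquad W_n(x):=e^{Y_n(x)-vn/2}=2^{n\gamma^2/2}e^{S_n(x)}. \]
By the Cameron--Martin theorem, $(S_j(x))_{j\le n}$ has law $\bP$ under $W_n(x)\,d\mathbb P$. We will use this without further comment.

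General fields are reduced to $X$ by the following result.

\begin{theorem}[{\cite[Theorem A]{JSW}}]\label{thm:JSW}
Suppose that two centred Gaussian fields on $D$ satisfy \eqref{eq:cov}. On any subdomain with compact closure in $D$, they can be coupled so that their difference is a H\"older continuous function.
\end{theorem}

\subsection{Convolution with mollifiers}

\begin{lemma}\label{lem:moll}
One can couple $h$ with $(Y_n)$ so that, with $n=n(\eps)$,
\[ \mu_\eps=\Psi_\eps W_nU_\eps\,\sigma, \]
where the factors have the following properties.
\begin{enumerate}[(1)]
\item $\Psi_\eps$ converges in probability, uniformly on $\supp\sigma$, to a positive continuous function $\Psi$ that does not depend on $\theta$. If $h=X$ then $\Psi=1$.
\item $U_\eps$ is a positive function of $(\Delta Y_j)_{j>n}$, with $\E[U_\eps(x)]=1$ and $\E[U_\eps(x)^2]\le Cn^{\gamma^2}$. Its restrictions to sets at distance more than $3\cdot2^{-n}$ are independent.
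\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem \ref{thm:JSW}, $h-X$ is continuous near $\supp\sigma$. The difference of the two covariances is also continuous, so $h_\eps-X_\eps$ and $\var h_\eps-\var X_\eps$ converge uniformly. It is therefore enough to treat $h=X$.

Let $U_\eps$ be the exponential of $(Y-Y_n)\star\theta_\eps$, normalised to have mean one. The covariance of $Y-Y_n$ is bounded in absolute value by $\gamma^2\log_+(2^{-n}/|x-y|)$. Moreover $n\le2^{-n}/\eps<2(n+1)$, and $\theta$ has finite logarithmic energy. So $(Y-Y_n)\star\theta_\eps$ has variance at most $\gamma^2\log n+C$, and (2) follows.

By the Borell--TIS inequality and a union bound over cubes of side $2^{-n}$, the supremum of $|\nabla Y_n|$ on a fixed compact set is at most $C\sqrt n\,2^n$ with probability tending to one. Hence $Y_n\star\theta_\eps-Y_n\to0$ uniformly in probability. By \eqref{eq:incr}, $\var(Y_n\star\theta_\eps)-vn\to0$. This gives (1).
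\end{proof}

We will combine this with a standard fact: if positive random measures $\nu_i$ on a compact set converge weakly in probability to $\nu$, and random functions $\Psi_i$ converge uniformly in probability to a continuous $\Psi$, then $\Psi_i\nu_i\to\Psi\nu$ weakly in probability.

\subsection{Balls and cubes}

Let $\cD_n$ be the set of dyadic cubes of side $2^{-n}$ with positive $\sigma$-measure. For $\sigma$-almost every $x$, we have $Q_n(x)\in\cD_n$ for all $n$, and we ignore the other points. No doubling property is needed to compare balls with cubes.

\begin{lemma}\label{lem:cubes}
For $\sigma$-almost every $x$, all large $n$ and all $r\in[2^{-n-1},2^{-n}]$,
\[ n^{-2}\le\sigma(B(x,r))/\sigma(Q_n(x))\le n^2. \]
\end{lemma}

\begin{proof}
Choose $n_0$ with $\sqrt d\,2^{-n_0}\le1/2$. Both sets contain $Q_{n+n_0}(x)$ and are contained in $B(x,\sqrt d\,2^{-n})$. The $\sqrt d\,2^{-n}$-neighbourhoods of the cubes in $\cD_{n+n_0}$ have bounded overlap, so
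\[ \int\frac{\sigma(B(x,\sqrt d\,2^{-n}))}{\sigma(Q_{n+n_0}(x))}\,\sigma(dx)\le C\sigma(D). \]
Now apply Markov's inequality and the Borel--Cantelli lemma.
\end{proof}

\subsection{Previous works on subcritical and critical chaos}

Kahane \cite{Kah} proved non-degeneracy when $\sigma$ has finite $s$-energy for some $s>\gamma^2/2$; see \cite{Ber,Sha} for convolution approximations and uniqueness. For multiplicative cascades acting on a general measure, Barral and Jin \cite{BJ} obtained nearly sharp criteria in terms of dimensions, which are sharp for Gibbs measures. The expression in \eqref{eq:regular} is the mass near the root under the rooted measure, familiar from the work of Peyri\`ere and from \cite{LPP}. The point of Theorem \ref{thm:criterion} is that its boundedness alone decides the question, for every $\sigma$.

At criticality, the closest result is due to Lacoin \cite{Lac2}. He takes $\gamma=\sqrt{2d}$ and assumes an energy form of \eqref{eq:dini}, in which $\rho_0$ is a lower envelope of the three-dimensional Bessel process. He shows that the usual normalisations then converge to a non-trivial limit, and that this condition is essentially optimal for them. Earlier, Rhodes and Vargas \cite{RV} treated the occupation measure of planar Brownian motion. For branching random walks in a time-dependent random environment, a derivative martingale built from a quenched harmonic function appears in \cite{HL}.

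We borrow the overall scheme of our convergence proof from \cite{DRSV1,Ber,Pow,Lac1}: truncate at a barrier that the field never crosses, and then apply a second moment bound on a smaller good event. The comparison with $\F_m$-conditional expectations follows \cite{Lac1}. The regression in Lemma \ref{lem:max} is in the spirit of the orthogonal projections in \cite{Pow}. The Cameron--Martin formula has been used for smooth moving boundaries in \cite{AK}, and correlation inequalities for random ones in \cite{MM}.

\subsection{Random walks below a barrier}

For any sequence $(a_j)_{j\ge1}$ we put $a_0=0$ and $\Delta a_j=a_j-a_{j-1}$. For a sequence $b$ with values in $(-\infty,\infty]$, let
\[ A_n(b):=\{S_j\le b_j\text{ for }1\le j\le n\},\qquad p_n(b):=\bP(A_n(b)), \]
\[ H_{j,n}(z):=\bP(S_i\le b_i\text{ for }j<i\le n\mid S_j=z). \]
The function $H_{j,n}$ is non-increasing. We recall three standard facts. The first is that
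\begin{equation}\label{eq:flat}
p_n(0)\sim(\pi n)^{-1/2},\qquad p_n(y)\le C(1+y)n^{-1/2}\ \text{ for constants }y\ge0.
\end{equation}
The second is the Cameron--Martin formula
\begin{equation}\label{eq:CM}
\bE\Big[e^{-\frac1v\sum_{j\le n}\Delta a_j\Delta S_j};A_n(b)\Big]=e^{\frac1{2v}\sum_{j\le n}(\Delta a_j)^2}p_n(b+a).
\end{equation}
The third is the FKG inequality: under $\bP(\cdot\mid A_n(b))$, increasing functions of $(S_1,\dots,S_n)$ are positively correlated. This holds because the density is multivariate totally positive \cite{KR}. In particular, lowering the barrier or increasing $n$ pushes the conditioned walk stochastically downwards.

An \emph{envelope} is a concave non-decreasing sequence $(\rho(j))_{j\ge0}$ with $\rho(0)=0$ and $\rho(j)\ge\sqrt j$. Note that $\rho(j)/j$ is then non-increasing.

\begin{lemma}\label{lem:key}
There is a constant $C_0$, depending only on $v$, with the following property. If $\rho$ is an envelope, $b_j\ge-\rho(j)$ for $j\le n$, and $a$ is non-negative and non-decreasing, then
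\[ 0\le\log\frac{p_n(b+a)}{p_n(b)}\le C_0\sum_{j\le n}\Delta a_j\,\frac{\rho(j)}j. \]
\end{lemma}

\begin{proof}
Put $\lambda_j(b):=-\bE[\Delta S_j\mid A_n(b)]$ for $j\le n$, and $\lambda_{n+1}(b)=0$. By \eqref{eq:CM}, for any sequence $a$,
\begin{equation}\label{eq:deriv}
\frac{d}{ds}\log p_n(b+sa)=\frac1v\sum_{j\le n}\Delta a_j\,\lambda_j(b+sa).
\end{equation}
So it is enough to prove that $\lambda_j(b)\le C\rho(j)/j$ whenever $b\ge-\rho$.

Take $a=\I_{\{j\}}$ in \eqref{eq:deriv}. The left-hand side is non-negative, so $\lambda_j(b)\ge\lambda_{j+1}(b)$. Together with FKG, this gives
\[ j\lambda_j(b)\le-\bE[S_j\mid A_n(b)]\le-\bE[S_j\mid A_n(-\rho)]. \]
Under $\bP(\cdot\mid A_n(-\rho))$, the law of $S+\rho$ is $\bP(\cdot\mid A_n(0))$ tilted by the exponential of
\[ \frac1v\sum_{i\le n}\Delta\rho(i)\Delta S_i=\frac1v\sum_{i<n}\big(\Delta\rho(i)-\Delta\rho(i+1)\big)S_i+\frac1v\Delta\rho(n)S_n. \]
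This is an increasing function of $S$, since $\rho$ is concave and non-decreasing. By FKG again,
\[ j\lambda_j(b)\le\rho(j)+\bE[\,|S_j|\mid A_n(0)]. \]
The last term increases with $n$, so we may assume $n\ge2j$ when bounding it. By the Markov property and \eqref{eq:flat}, it is then at most $C\,\bE[1+S_j^2;A_j(0)]$. If $\tau$ is the first time that $S$ is positive, then
\[ \bE[S_j^2;A_j(0)]\le\bE[S_{j\wedge\tau}^2]=v\,\bE[j\wedge\tau]\le C\sqrt j. \]
Since $\sqrt j\le\rho(j)$, the proof is complete.
\end{proof}

We call $(\rho,\phi)$ an \emph{admissible pair} if $\rho$ is an envelope, $\phi$ is non-decreasing with $\phi(j)\ge\log(j+1)$, and
\begin{equation}\label{eq:adm}
\sum_j\Delta\phi(j)\,\frac{\rho(j)}j<\infty.
\end{equation}
In this case $\rho(j)/j\to0$. By Kronecker's lemma $\phi(j)\rho(j)/j\to0$, and so $\phi\le C\rho$. The pair remains admissible if $\rho$ is multiplied by a constant larger than one. Lemma \ref{lem:key} and \eqref{eq:adm} give the following, for fixed $K$:
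\begin{equation}\label{eq:late}
\frac{p_n(b+K\phi\I_{[m,\infty)})}{p_n(b)}\longrightarrow1\quad\text{as }m\to\infty,\text{ uniformly in $n$ and in }b\ge-K\rho.
\end{equation}

\begin{lemma}\label{lem:walk}
Let $(\rho,\phi)$ be admissible, and let $b\ge-\rho$ be real-valued. The following hold, with constants that do not depend on $b$ or $n$.
\begin{enumerate}[(1)]
\item $p_n(b+\beta)\le Ce^{\beta/2}p_n(b)$ for all $\beta\ge0$.
\item If $|b'-b|\le K\phi$ for some $K$, then $p_n(b')/p_n(b)$ has a limit in $(0,\infty)$.
\item For fixed $m$ and $\beta$, $H_{m,n}(S_m-\beta)/p_n(b)$ converges in $L^1(\bP)$ as $n\to\infty$.
\item $\bE[e^{u|\Delta S_j|}\mid A_n(b)]\le C(u)$ for all $j\ge1$ and $u\ge0$.
\item For fixed $K,\delta>0$, as $m\to\infty$ and uniformly in $b$ and $n\ge m$,
\[ \bP\big(-\delta j\le S_j\le b_j-K\phi(j)\text{ for }m\le j\le n\mid A_n(b)\big)\to1. \]
\item There are $\delta>0$ and $m_0$ such that, for $m_0\le j\le n$ and $-\delta j\le z\le b_j$,
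\[ H_{j,n}(z)/p_n(b)\le e^{(b_j-z)/2}/p_j(b). \]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose $m$ with $C_0\rho(m)/m\le1/2$. Let $\tilde b$ equal $+\infty$ before time $m$, and $b$ from time $m$ onwards. Lemma \ref{lem:key} with $a=\beta\I_{[m,\infty)}$ gives $p_n(b+\beta)\le e^{\beta/2}p_n(\tilde b)$. By FKG, $p_n(b)\ge p_m(-\rho)\,p_n(\tilde b)$.

\medbreak
(2) Comparing both barriers with $b\wedge b'$, and enlarging $\rho$, we may assume that $b\le b'$. Let $b^m$ equal $b'$ up to time $m$, and $b$ afterwards. By \eqref{eq:late}, $p_n(b')/p_n(b^m)\to1$ as $m\to\infty$, uniformly in $n$. For $n\ge m$, the ratio $p_n(b)/p_n(b^m)$ equals $\bP(A_m(b)\mid A_n(b^m))$. It is positive, and non-decreasing in $n$ by FKG, so it has a positive limit. The claim follows.

\medbreak
(3) We have $H_{m,n}(z)=p_{n-m}(b_{m+\cdot}-z)$, and $b_{m+\cdot}\ge-(1+\rho(m))\rho$. By (1) and (2), $H_{m,n}(z)/H_{m,n}(0)$ is at most $C(m)e^{|z|/2}$, and has a positive limit for each $z$. By dominated convergence,
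\[ p_n(b)/H_{m,n}(0)=\bE[H_{m,n}(S_m)/H_{m,n}(0);A_m(b)] \]
also has a positive limit. A second application of dominated convergence gives (3).

\medbreak
(4) For $j>n$ this is clear. For $j\le n$, use \eqref{eq:CM} with $a=\pm uv\I_{[j,\infty)}$, followed by Lemma \ref{lem:key}.

\medbreak
(5) The upper bound on $S_j$ is \eqref{eq:late}, applied to $b-K\phi\I_{[m,\infty)}$. For the lower bound, use \eqref{eq:CM} with $a_i=\delta(i\wedge j)$. Since $\sum_{i\le j}\rho(i)/i=o(j)$, Lemma \ref{lem:key} gives
\[ \bE[e^{-\delta S_j/v}\mid A_n(b)]\le e^{\delta^2j/(2v)+o(j)}. \]
Thus $\bP(S_j<-\delta j\mid A_n(b))\le e^{-\delta^2j/(2v)+o(j)}$, which is summable in $j$.

\medbreak
(6) As $H_{j,n}$ is non-increasing, $p_n(b)\ge H_{j,n}(z)\,p_j(\tilde b)$, where $\tilde b$ is $b$ with $b_j$ replaced by $z$. Apply Lemma \ref{lem:key} to $\tilde b$, with the envelope $i\mapsto\rho(i)+\delta i$ and with $a=(b_j-z)\I_{[j,\infty)}$. We obtain
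\[ \log\big(p_j(b)/p_j(\tilde b)\big)\le C_0(b_j-z)\big(\rho(j)/j+\delta\big). \]
Now take $\delta=1/(4C_0)$, and $m_0$ such that $\rho(m_0)/m_0\le\delta$.
\end{proof}

\section{Convergence below a barrier}\label{sec:barrier}

Fix an admissible pair $(\rho,\phi)$. In this section a \emph{barrier} assigns a real number $b(Q)\ge-\rho(n)$ to each $Q\in\cD_n$, $n\ge1$. We write $b_n(x)=b(Q_n(x))$, $b(x)=(b_n(x))_{n\ge1}$ and $p_n(x)=p_n(b(x))$. The function $p_n$ is constant on the cubes of $\cD_n$. Given a Borel set $E$, we consider two hypotheses:
\begin{enumerate}
\item[(H1)] $\displaystyle\sum_{n\ge1}\sum_{Q\in\cD_n}2^{-n\gamma^2/2}e^{-b(Q)}p_{n-1}(Q)<\infty$;
\item[(H2)] for $\sigma$-almost every $x\in E$ there is $K(x)<\infty$ such that, for all $n\ge1$,
\[ b_n(x)\le f_n(x)+\log p_n(x)+K(x)\phi(n). \]
\end{enumerate}
For $\beta\ge0$, put $\ell_\beta(x):=\lim_np_n(b(x)+\beta)/p_n(x)$. This limit exists by Lemma \ref{lem:walk}(2), and is at least $1$.

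\begin{proposition}\label{prop:main}
Assume (H1) and (H2), and let $M_\eps:=\I_E\,\mu_\eps/p_{n(\eps)}$. There is a finite random measure $M$, not depending on $\theta$, with the following properties.
\begin{enumerate}[(1)]
\item If $\eps_i\to0$, and $\varphi_i\ge0$ are uniformly bounded Borel functions converging weak-$*$ in $L^\infty(\sigma)$ to $\varphi$, then $M_{\eps_i}(\varphi_i)\to M(\varphi)$ in probability.
\item Almost surely $M$ has no atoms. For each Borel set $\Os$, $M(\Os)>0$ a.s.\ if $\sigma(\Os\cap E)>0$, and $M(\Os)=0$ a.s.\ otherwise.
\item If $h=X$, then $\E[M(\varphi)]\ge\int_E\varphi\,\ell_\beta\,d\sigma$ for all bounded Borel $\varphi\ge0$ and all $\beta\geq 0$.
\end{enumerate}
\end{proposition}

\subsection{Maxima of the field}

We first check that (H1) prevents the field from crossing the barrier. Let
\[ L_n^\beta(x):=\{S_j(x)\le b_j(x)+\beta\text{ for }1\le j\le n\},\qquad
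\mathcal C_\beta:=\bigcap_{n\ge1}\bigcap_{Q\in\cD_n}\Big\{\sup_QS_n\le b(Q)+\beta\Big\}. \]

\begin{lemma}\label{lem:max}
Under (H1), $\mathbb P(\mathcal C_\beta^c)\le Ce^{-\beta/2}$.
\end{lemma}

\begin{proof}
Let $Q\in\cD_n$ have centre $y$. Gaussian regression on the variables $\Delta Y_j(y)$ gives
\[ Y_n(x)-Y_n(y)=\sum_{j\le n}\Big(\frac{\Gamma_j(x-y)}v-1\Big)\Delta Y_j(y)+Z(x), \]
where $Z$ is a centred Gaussian field, independent of these variables, with $Z(y)=0$. The increments of $Z$ have smaller variance than those of $Y_n$. So by \eqref{eq:incr}, Dudley's bound and the Borell--TIS inequality, $\E[\exp(\sup_QZ)]\le C$. The coefficients in the sum are at most $C2^{j-n}$ in absolute value on $Q$. Therefore
\begin{equation}\label{eq:sup}
\begin{split}
\E\big[e^{\sup_QS_n};L_{n-1}^\beta(y)\big]
&\le C2^{-n\gamma^2/2}\,\bE\Big[e^{C\sum_{j\le n}2^{j-n}|\Delta S_j|};A_{n-1}(b(y)+\beta)\Big]\\
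&\le C2^{-n\gamma^2/2}\,p_{n-1}(b(y)+\beta).
\end{split}
\end{equation}
The second line uses H\"older's inequality, with weights $2^{j-n-1}$, and Lemma \ref{lem:walk}(4).

If $\mathcal C_\beta$ fails, consider the first generation $n$ at which it does so, and a cube $Q\in\cD_n$ where this happens. The ancestors of $Q$ also have positive measure, so $L_{n-1}^\beta(y)$ holds, while $\sup_QS_n>b(Q)+\beta$. By \eqref{eq:sup}, Markov's inequality and Lemma \ref{lem:walk}(1), this has probability at most
\[ Ce^{-\beta/2}\,2^{-n\gamma^2/2}e^{-b(Q)}p_{n-1}(Q). \]
Summing over $Q$ and $n$ gives the result.
\end{proof}

The same regression, with no barrier event, shows that
\begin{equation}\label{eq:supfree}
\E\big[e^{\sup_QS_n}\big]\le C2^{-n\gamma^2/2}\qquad(Q\in\cD_n).
\end{equation}

\subsection{The truncated measures}

With $n=n(\eps)$, define
\[ N_\eps(dx):=\I_E(x)\frac{W_n(x)U_\eps(x)}{p_n(x)}\,\sigma(dx),\qquad
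N_\eps^\beta(dx):=\I_{L_n^\beta(x)}N_\eps(dx)=:w_\eps^\beta(x)\,\sigma(dx). \]
Thus $M_\eps=\Psi_\eps N_\eps$, and $N_\eps=N_\eps^\beta$ on $\mathcal C_\beta$. By Lemma \ref{lem:walk}(1),
\begin{equation}\label{eq:mean}
\E[w_\eps^\beta(x)]=\I_E(x)\,p_n(b(x)+\beta)/p_n(x)\le Ce^{\beta/2}.
\end{equation}
The next lemma says that scales finer than $2^{-m}$ contribute little to $N_\eps^\beta$.

\begin{lemma}\label{lem:conc}
Assume (H2) and fix $\beta$. There is a sequence $\eta(m)\to0$ such that, whenever $n(\eps)\ge m$ and $|\varphi|\le1$,
\[ \E\big|N_\eps^\beta(\varphi)-\E[N_\eps^\beta(\varphi)\mid\F_m]\big|\le\eta(m),\qquad
\E\Big[\max_{Q\in\cD_m}N_\eps^\beta(Q)\Big]\le\eta(m). \]
\end{lemma}

\begin{proof}
Take $\delta$ and $m_0$ from Lemma \ref{lem:walk}(6). Let $m\ge m_0$, $n=n(\eps)$ and $q=\gamma^2+2$. For $K>0$, let $E_K$ be the set of $x\in E$ at which (H2) holds with constant $K$.

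\medbreak
\noindent\textbf{Step 1}: \emph{We restrict to a good event, at small cost in $L^1$.}

Let $G(x)$ be the event that $x\in E_K$ and
\begin{equation}\label{eq:good}
-\delta j\le S_j(x)\le b_j(x)-2(K+q)\phi(j)
\end{equation}
for all $m\le j\le n$. Put $\tilde w=w_\eps^\beta\I_G$ and $\tilde N=\tilde w\sigma$. Apply Lemma \ref{lem:walk}(5) to the sequence $b(x)+\beta$, with the constant $2(K+q)+\beta/\log2$. Together with \eqref{eq:mean}, this gives
\begin{equation}\label{eq:bad}
\E[N_\eps^\beta(D)-\tilde N(D)]\le C(\beta)\big(\sigma(E\setminus E_K)+o(1)\big),
\end{equation}
where $o(1)\to0$ as $m\to\infty$ for fixed $K$, uniformly in $\eps$.

\medbreak
\noindent\textbf{Step 2}: \emph{We show that $T_Q:=\E[\tilde N(Q)\mid\F_j]\le j^{-q}$ for all $Q\in\cD_j$ and $m\le j\le n$.}

The conditional expectation $\E[\tilde w(x)\mid\F_j]$ vanishes unless $x\in E_K$ and \eqref{eq:good} holds at time $j$. Suppose that both conditions hold. On $G(x)$ the walk stays below $b(x)$ from time $j$ to time $n$. So Lemma \ref{lem:walk}(6), \eqref{eq:good} and (H2) give
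\begin{align*}
\E[\tilde w(x)\mid\F_j]&\le W_j(x)\frac{H_{j,n}(S_j(x))}{p_n(x)}
\le\frac{2^{j\gamma^2/2}e^{b_j(x)}}{p_j(x)}\,e^{-(b_j(x)-S_j(x))/2}\\
&\le2^{j\gamma^2/2}e^{f_j(x)-q\phi(j)}\le\frac{j^{-q}}{\sigma(Q_j(x))}.
\end{align*}
Here $H_{j,n}$ refers to the sequence $b(x)$. Integrating over $Q$ proves the claim.

\medbreak
\noindent\textbf{Step 3}: \emph{We bound the variance one scale at a time.}

Let $m<j\le n$. We have $\E[\tilde N(\varphi)\mid\F_j]=\sum_{Q\in\cD_j}T_Q(\varphi)$, where $T_Q(\varphi):=\E[\tilde N(\varphi\I_Q)\mid\F_j]$. Each $T_Q(\varphi)$ is a function of the restrictions of $Y_1,\dots,Y_j$ to $Q$. Given $\F_{j-1}$, two of these variables are therefore independent when their cubes are at distance more than $2^{1-j}$. By Step 2,
\[ \E\Big[\big(\E[\tilde N(\varphi)\mid\F_j]-\E[\tilde N(\varphi)\mid\F_{j-1}]\big)^2\Big]
\le C\sum_{Q\in\cD_j}\E[T_Q(\varphi)^2]\le Cj^{-q}\,\E[\tilde N(|\varphi|)]. \]
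Similarly, given $\F_n$, the variables $\tilde N(\varphi\I_Q)$ with $Q\in\cD_n$ have bounded range of dependence, by Lemma \ref{lem:moll}(2). Their conditional second moments are at most $Cn^{\gamma^2}T_Q(|\varphi|)^2$. Hence
\[ \E\Big[\big(\tilde N(\varphi)-\E[\tilde N(\varphi)\mid\F_n]\big)^2\Big]\le Cn^{\gamma^2-q}\,\E[\tilde N(|\varphi|)]. \]
These increments are orthogonal, so
\begin{equation}\label{eq:var}
\E\Big[\big(\tilde N(\varphi)-\E[\tilde N(\varphi)\mid\F_m]\big)^2\Big]\le\frac Cm\,\E[\tilde N(|\varphi|)]\le\frac{C(\beta)}m.
\end{equation}
Apply the first inequality in \eqref{eq:var} to $\varphi=\I_Q$, and use Step 2 with $j=m$. This gives
\begin{equation}\label{eq:atoms}
\sum_{Q\in\cD_m}\E[\tilde N(Q)^2]\le C(\beta)/m.
\end{equation}
The lemma follows from \eqref{eq:bad}, \eqref{eq:var} and \eqref{eq:atoms}, on choosing first $K$ and then $m$ large.
\end{proof}

\subsection{Convergence}

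\begin{proof}[Proof of Proposition \ref{prop:main}]
For $n=n(\eps)\ge m$, we have
\[ \E[w_\eps^\beta(x)\mid\F_m]=\I_E(x)W_m(x)\I_{L_m^\beta(x)}\,\frac{H_{m,n}(S_m(x)-\beta)}{p_n(x)}. \]
By Lemma \ref{lem:walk}(3), this converges in $L^1(\mathbb P)$ as $\eps\to0$, for each $x$. By \eqref{eq:mean} and dominated convergence, it converges in $L^1(\mathbb P\otimes\sigma)$. The limit, $\zeta_m^\beta$, does not depend on $\theta$.

Together with Lemma \ref{lem:conc}, this shows that $N_\eps^\beta(\varphi)$ is Cauchy in $L^1$ for every bounded Borel $\varphi$. Its limit $N^\beta(\varphi)$ satisfies
\begin{equation}\label{eq:limit}
\E[N^\beta(\varphi)]=\int_E\varphi\,\ell_\beta\,d\sigma,\qquad
\E\Big|N^\beta(\varphi)-\int\varphi\,\zeta_m^\beta\,d\sigma\Big|\le\eta(m)\|\varphi\|_\infty.
\end{equation}
In particular the limit does not depend on $\theta$. The map $\varphi\mapsto N^\beta(\varphi)$ is linear, positive and continuous from $L^1(\sigma)$ to $L^1(\mathbb P)$. By the Riesz representation theorem, applied along a countable dense family of continuous functions, it is given by a finite random measure $N^\beta$. The second bound in Lemma \ref{lem:conc} passes to the limit, so $N^\beta$ has no atoms.

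Let $\varphi_i\to\varphi$ be as in (1). For fixed $m$, we have $\int\varphi_i\zeta_m^\beta\,d\sigma\to\int\varphi\,\zeta_m^\beta\,d\sigma$ almost surely and in $L^1$. The bounds in Lemma \ref{lem:conc} and \eqref{eq:limit} are uniform over test functions. Hence $N_{\eps_i}^\beta(\varphi_i)\to N^\beta(\varphi)$ in $L^1$.

On $\mathcal C_\beta$ we have $N^{\beta'}=N^\beta$ for all $\beta'\ge\beta$. By Lemma \ref{lem:max}, we can therefore define a finite non-atomic random measure $N$ by setting $N=N^\beta$ on $\mathcal C_\beta$, for integer $\beta$. It satisfies $N_{\eps_i}(\varphi_i)\to N(\varphi)$ in probability, and $N\ge N^\beta$ for all $\beta$. Multiplying the $\varphi_i$ by continuous functions, we see that $\varphi_iN_{\eps_i}\to\varphi N$ weakly in probability. Lemma \ref{lem:moll} now gives (1) with $M=\Psi N$, and (3) follows from \eqref{eq:limit}.

If $\sigma(\Os\cap E)=0$, then $N(\Os)=0$ almost surely. Otherwise $\E[N(\Os)]>0$ by \eqref{eq:limit}. For each $j$, the variable $\int_\Os W_j^{-1}dN$ is the limit in probability of $\int_\Os W_j^{-1}dN_\eps$. It is thus a function of $(\Delta Y_i)_{i>j}$, and it is positive exactly when $N(\Os)$ is. By Kolmogorov's zero-one law, $N(\Os)>0$ almost surely. This proves (2).
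\end{proof}

\begin{remark}
The martingale $\zeta_m^\beta$ plays the role of the truncated derivative martingale of \cite{DRSV1}. The linear factor appearing there is replaced by a harmonic function for the walk killed at the barrier $b(x)+\beta$.
\end{remark}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Non-degeneracy}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
For a deterministic sequence $(a_n)$, the event $\{\sup_n(S_n-a_n)<\infty\}$ has probability $0$ or $1$. Since $\sum_n(\Delta\log(n+1))^2<\infty$, the Cameron--Martin theorem shows that this probability is unchanged if $a_n$ is modified by $O(\log n)$. If the probability is $1$ then $a_n\to\infty$, because $S$ is almost surely unbounded above along any fixed subsequence.

Realise $S_n$ as $\gamma\mathsf B_{n\log2}$. The oscillation of $\mathsf B$ on $[n\log2,(n+1)\log2]$ is almost surely $O(\log n)$. By Lemma \ref{lem:cubes}, it follows that for $\sigma$-almost every $x$,
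\[ x\in\mathcal R\quad\Longleftrightarrow\quad\sup_n\,(S_n-f_n(x))<\infty\quad\bP\text{-almost surely}. \]

Take the admissible pair $\rho(n)=\sqrt n$, $\phi(n)=\log(n+1)$, and the barrier
\[ b_n(x)=\max\{f_n(x)+2\log(n+1),0\}. \]
The term indexed by $Q\in\cD_n$ in (H1) is at most $\sigma(Q)/(n+1)^2$, so (H1) holds. Write $p_\infty=\lim_np_n$.

If $p_\infty(b(x)+\beta)>0$ for some $\beta$, then $b_n(x)\to\infty$. So $b_n(x)=f_n(x)+2\log(n+1)$ for large $n$, and $x$ is regular. Consequently
\[ \E\int_{D\setminus\mathcal R}W_nU_\eps\I_{L_n^\beta}\,d\sigma=\int_{D\setminus\mathcal R}p_n(b(x)+\beta)\,\sigma(dx)\longrightarrow0. \]
By Lemmas \ref{lem:max} and \ref{lem:moll}, $\mu_\eps(D\setminus\mathcal R)\to0$ in probability.

If $x$ is regular, then $f_n(x)\to\infty$ and $p_\infty(b(x)+\beta)\to1$ as $\beta\to\infty$. Since $p_n(x)\ge p_n(0)\ge cn^{-1/2}$, (H2) holds with $E=\mathcal R$. For $\Os\subset\mathcal R$, Proposition \ref{prop:main}(1) gives
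\[ \mu_\eps(\Os)=M_\eps(p_{n(\eps)}\I_\Os)\longrightarrow M(p_\infty\I_\Os)\quad\text{in probability}. \]
Suppose that $h=X$. By Proposition \ref{prop:main}(3), the limit has expectation at least
\[ \sup_\beta\int_\Os p_\infty(b(x)+\beta)\,\sigma(dx)=\sigma(\Os)=\E[\mu_\eps(\Os)]. \]
By Scheff\'e's lemma, the convergence holds in $L^1$.

For general $h$, the covariance of $h_\eps$ on $\supp\sigma$ is at most that of $X_\eps+\mathcal N$, where $\mathcal N$ is an independent centred Gaussian constant whose variance does not depend on $\eps$. Kahane's convexity inequality \cite{Kah} says that increasing the covariance increases the expectation of any convex function of the total mass. Applied to $t\mapsto(t-L)_+$, it transfers uniform integrability from $X$ to $h$.
\end{proof}

\subsection{Existence and uniqueness of the critical measure}

\begin{proof}[Proof of Theorem \ref{thm:critical}(i)]
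Take $\rho$ as in the introduction, with $\rho(0)=0$, and $\phi(n)=\log(n+1)$. The integral condition on $\rho_0$ makes this pair admissible. By Proposition \ref{prop:main}, it is enough to check (H1) and (H2), with $E=D$, for the barrier \eqref{eq:recursion}. The term indexed by $Q\in\cD_n$ in (H1) is again at most $\sigma(Q)/(n+1)^2$.

For (H2), Lemma \ref{lem:key} with $b=-\rho$ and $a=\rho$, together with \eqref{eq:flat}, gives
\begin{equation}\label{eq:cost}
\log\frac1{p_n(x)}\le\log\frac1{p_n(-\rho)}\le C\log(n+1)+C_0\sum_{j\le n}\Delta\rho(j)\frac{\rho(j)}j=o(\rho(n)).
\end{equation}
Fix a point $x$ at which \eqref{eq:dini} holds, and drop it from the notation. Since $Q_n(x)\subset B(x,\sqrt d\,2^{-n})$, we have $f_n\ge-\rho(n)/2$ for large $n$. By \eqref{eq:cost}, the maximum in \eqref{eq:recursion} is eventually attained by its first term. So for large $n$,
\[ b_n=f_n+\log p_n+2\log(n+1)+\kappa_n,\qquad\text{where }\kappa_n:=\log(p_{n-1}/p_n)\ge0. \]
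It remains to show that $\kappa_n$ is bounded.

As $\sigma(Q_n(x))$ is non-increasing, $f_n\ge f_{n-1}-v/2$. Hence $b_n\ge b_{n-1}-v/2-\kappa_{n-1}$ for large $n$. By considering the event $\{\Delta S_n\le0\}$, we see that $p_n\ge\frac12p_{n-1}(\tilde b)$, where $\tilde b$ is $b$ with $b_{n-1}$ replaced by $b_{n-1}\wedge b_n$. Since $\tilde b\ge-2\rho$, Lemma \ref{lem:key} gives
\[ \kappa_n\le\log2+2C_0\frac{\rho(n-1)}{n-1}\Big(\frac v2+\kappa_{n-1}\Big)\le1+\frac{\kappa_{n-1}}2 \]
for large $n$. Thus $\kappa_n$ is bounded, and (H2) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:critical}(ii)]
Suppose that $\nu_i=c_i\mu_{\eps_i}$ converges setwise to $\nu$. Write $\nu_i=u_iM_{\eps_i}$, where $u_i=c_ip_{n(\eps_i)}$. We claim first that
\begin{equation}\label{eq:tight}
\lim_{L\to\infty}\limsup_{i\to\infty}\sigma(u_i>L)=0.
\end{equation}
If not, then along a subsequence there are $L_i\to\infty$ such that $\I_{\{u_i>L_i\}}$ converges weak-$*$ to some $\varphi\ne0$. By Proposition \ref{prop:main}, $M_{\eps_i}(u_i>L_i)\to M(\varphi)$ in probability, and $M(\varphi)>0$ almost surely. Then $\nu_i(D)\to\infty$ in probability, which is a contradiction.

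Each map $\Os\mapsto\nu_i(\Os)$ is additive and continuous, from the complete metric space of Borel sets modulo $\sigma$-null sets to the space $L^0(\mathbb P)$. These maps converge pointwise. The Vitali--Hahn--Saks theorem, whose Baire category proof applies unchanged to $L^0$-valued measures, shows that they are equicontinuous. That is, $\nu_i(\Os)\to0$ in probability as $\sigma(\Os)\to0$, uniformly in $i$. By \eqref{eq:tight},
\begin{equation}\label{eq:tail}
\lim_{L\to\infty}\limsup_{i\to\infty}\E[1\wedge\nu_i(u_i>L)]=0.
\end{equation}

Pass to a subsequence along which $u_i\I_{\{u_i\le L\}}$ has a weak-$*$ limit $u^L$ for every integer $L$. The functions $u^L$ increase to some $u$. By Proposition \ref{prop:main}(1), $\nu_i(\Os\cap\{u_i\le L\})\to M(u^L\I_\Os)$ in probability. Letting $L\to\infty$ and using \eqref{eq:tail}, we find that $\nu(\Os)=M(u\I_\Os)$ almost surely, for every Borel set $\Os$.
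\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:explicit}]
The proof of uniqueness used only Proposition \ref{prop:main}. So in each case it is enough to find a barrier satisfying (H1) and (H2) with $E=D$. Note that $f_n(x)\ge-n^a-C$ for large $n$.

(i) Choose $a'\in(\max(a,0),1/2)$, and take $\rho(n)=\sqrt n$, $\phi(n)=n^{a'}+\log(n+1)$ and $b_n=n^{a'}$. The pair is admissible. (H1) holds because $\#\cD_n\le C2^{n\gamma^2/2}e^{n^a}$, and (H2) holds because $p_n\ge cn^{-1/2}$. By Lemma \ref{lem:walk}(2) and \eqref{eq:flat}, $\sqrt{\log(1/\eps)}\,p_{n(\eps)}$ converges to a positive constant.

(ii) Take $\rho(n)=n^{a'}$ and $\phi(n)=n^{2a'-1}+\log(n+1)$. This pair is admissible because $3a'<2$. (H1) holds as before. The second inequality in \eqref{eq:cost} gives $\log(1/p_n)\le C\phi(n)$. Since $b_n=f_n+2\log(n+1)$ for large $n$, (H2) follows.
\end{proof}

\subsection{Below the critical dimension}

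\begin{proof}[Proof of Theorem \ref{thm:nogo}]
Let $\nu$ be a non-atomic setwise limit of $c_i\mu_{\eps_i}$, and suppose that it is not almost surely zero. Put $N=\Psi^{-1}\nu$. By Lemma \ref{lem:moll}, $N$ is the weak limit in probability of $c_iW_{n(\eps_i)}U_{\eps_i}\sigma$. Hence $W_j^{-1}N$ is independent of $\F_j$, for every $j$. Define a probability measure on pairs $(x,\omega)$ by
\[ \mathbb Q(dx,d\omega)\ \propto\ e^{-N(D)}N(dx)\,\mathbb P(d\omega), \]
and let $\mathcal H_j$ be generated by $x$ and $\F_j$. We will show that
\begin{equation}\label{eq:thick}
\liminf_{n\to\infty}S_n(x)/n\ge0\qquad\mathbb Q\text{-almost surely}.
\end{equation}

Let $0<u\le1/(2v)$, and let $F\ge0$ be $\mathcal H_{j-1}$-measurable. Condition on $\F_{j-1}$ and $W_j^{-1}N$, and apply the Cameron--Martin theorem to the field $\Delta Y_j$. Weighting by $e^{-u\Delta S_j(x)}$ shifts this field by $-u\Gamma_j(x-\cdot)$, and so
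\[ \mathbb Q\big[Fe^{-u\Delta S_j(x)}\big]
=e^{u^2v/2}\,\mathbb Q\Big[F\exp\Big(\int\big(1-e^{-u\Gamma_j(x-y)}\big)N(dy)\Big)\Big]. \]
The integral is at most $\frac12N(B(x,2^{1-j}))$. It follows that
\[ \mathbb Q\big[e^{-u\Delta S_j(x)}\mid\mathcal H_{j-1}\big]\le e^{u^2v/2}\chi_j,\qquad
\chi_j:=\mathbb Q\big[e^{\frac12N(B(x,2^{1-j}))}\mid\mathcal H_{j-1}\big]. \]
The variable $e^{N(D)/2}$ is $\mathbb Q$-integrable, and $N$ has no atoms. By dominated convergence for conditional expectations along a filtration (Hunt's lemma), $\chi_j\to1$ almost surely. The process
\[ e^{-uS_n(x)-u^2vn/2}\prod_{j\le n}\chi_j^{-1} \]
is a non-negative supermartingale, so it is almost surely bounded. Therefore $\liminf_nS_n(x)/n\ge-uv/2$. Letting $u\to0$ gives \eqref{eq:thick}.

On the other hand, for $Q\in\cD_n$, \eqref{eq:supfree} shows that $\sup_QS_n$ exceeds $f_n(Q)+2\log n$ with probability at most $C\sigma(Q)/n^2$. By the Borel--Cantelli lemma, almost surely this happens for only finitely many cubes. Combined with \eqref{eq:thick}, this shows that $\nu$ is carried by the deterministic set $\{x:\liminf_nf_n(x)/n\ge0\}$. By our hypothesis and Lemma \ref{lem:cubes}, this set is $\sigma$-null. A setwise limit gives it no mass, and we have a contradiction.
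\end{proof}

\begin{remark}
Theorems \ref{thm:critical} and \ref{thm:nogo} leave one case undecided: measures of lower local dimension exactly $\gamma^2/2$ for which \eqref{eq:dini} fails for every allowed $\rho_0$. For these, Lemma \ref{lem:key} no longer shows that a logarithmic shift of the barrier is harmless. We expect that a critical measure still exists, with a less explicit normalisation, but we have not proved this. We also make no claim about renormalisations that converge only weakly, since their limits may charge $\sigma$-null sets.
\end{remark}

\end{document}
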